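\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\Aut}{\operatorname{Aut}}

\title[Growth of Feynman periods]{Spanning forests and Lipatov's growth rate for the periods of $\phi^4$ theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the average period of a primitive $\phi^4$ graph with $\ell$ loops is $(3/2+o(1))^\ell$, the rate predicted by instanton calculus. The same rate holds for all but a superexponentially small proportion of the graphs, and for every family of expanders of growing girth. It is also the smallest possible: using the Dodgson identity for spanning forests, we show that every period is at least $c\,\ell^{-7}(3/2)^\ell$.
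\end{abstract}

\maketitle

\section{Introduction}

In 1977 Lipatov \cite{Lip} argued, from a saddle point of the functional integral, that the coefficients of the beta function of four-dimensional $\phi^4$ theory grow factorially, at an exponential rate fixed by the action of an instanton. The beta function depends on a renormalization scheme, but the contribution of a primitive graph does not. It is a positive number, the \emph{period} of the graph. A conjecture going back to McKane, Wallace and de Alcantara Bonfim \cite{MWB} says that the primitive graphs already account for the instanton asymptotics (see \cite{KP,Bal}). After dividing by the number of graphs, the prediction is that the average period at $\ell$ loops behaves like
\begin{equation}\label{pred}
C\,\ell^{5/2}\,(3/2)^\ell .
\end{equation}

The number $3/2$ is not visible in the periods which have been computed exactly. The zigzag graphs, for instance, have periods
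\[
6\zeta(3),\qquad 20\zeta(5),\qquad \tfrac{441}{8}\zeta(7),\qquad 168\zeta(9),\quad\ldots
\]
which grow like $4^\ell\ell^{-3/2}$ \cite{BS}. The average has been studied by large numerical computations \cite{KP,Bal,BF}. The aim of this paper is to prove that its exponential growth rate is $3/2$, and to show that this number is a property of individual graphs. Our results are the following.

\begin{enumerate}
\item Every primitive $\phi^4$ graph with $\ell$ loops has period at least $c\,\ell^{-7}(3/2)^\ell$, for an absolute constant $c>0$ (Theorem \ref{lower}).
\item Along any sequence of primitive graphs which are expanders and whose girth tends to infinity, the period is $(3/2+o(1))^\ell$ (Theorem \ref{girth}).
\item For all $\varepsilon,A>0$ and large $\ell$, the proportion of primitive graphs whose period exceeds $(3/2+\varepsilon)^\ell$ is at most $\ee^{-A\ell}$. For each real $k$, the average of the $k$th power of the period is $(3/2+o(1))^{k\ell}$ (Theorem \ref{average}).
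\end{enumerate}
In particular, the Borel transform of the primitive part of the beta function has exactly the radius of convergence predicted by Lipatov (Corollary \ref{beta}). We do not obtain the factor $C\ell^{5/2}$ in \eqref{pred}, which remains conjectural.

Lipatov's rate was established for the superrenormalizable theories in two and three dimensions by Breen \cite{Bre} and by Magnen and Rivasseau \cite{MR}. In four dimensions, exponential bounds on individual graphs are due to de Calan and Rivasseau \cite{dCR}. The closest earlier result is that of Magnen, Nicol\`o, Rivasseau and S\'en\'eor \cite{MNRS}, who proved an \emph{upper} bound with the sharp constant for the \emph{sum} of the renormalon-free terms in the perturbative expansion. Our upper bound for the first moment is the analogue of their theorem for periods. To our knowledge the lower bound (1), the asymptotics (2) of individual graphs and the concentration in (3) have no precedent.

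\subsection{Outline}
Brown and Yeats \cite{BY} compare the periods of two graphs without evaluating either one. They expand the minors of the graph matrix in spanning forests, and use the Dodgson identity to follow a period through an operation on the graph. The quantity which they follow is the transcendental weight. Spanning forests and one case of the Dodgson identity also appear below, where we follow the size of a period under passage to a double cover. What we need from the Dodgson identity is that its right-hand side is a square, and so has a sign.

In \S\ref{sectSigns} we replace spanning trees by rooted spanning forests, which gives a regularized period $Z(\Gamma)$ for every $4$-regular graph $\Gamma$. The Dodgson identity, combined with a correlation inequality of Ruozzi \cite{Ru}, shows that $\log Z$ per vertex does not increase under double covers.

In \S\ref{sectTree} we show that $\log Z$ per vertex has the same limit along all sequences of graphs which are locally trees. We may therefore compute the limit on a random graph, where it is given by the sharp Hardy--Littlewood--Sobolev inequality. This is the source of the number $3/2$.

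In \S\ref{sectGrowth} we remove the regularization. For the lower bound this is easy. For the upper bound we show that on an expanding graph nearly all Schwinger parameters lie in boundedly many ranges of scales, and that the gaps between these ranges can be closed at a subexponential cost.

\subsection{Background}
Graphs may have self-loops and multiple edges. Throughout, $\Gamma$ is a $4$-regular graph with $n$ vertices, and $\partial S$ is the set of edges leaving a set $S$ of vertices.

\begin{definition}
A simple $4$-regular graph $\Gamma$ is \emph{completed primitive} if $|\partial S|\geq 6$ whenever $2\leq |S|\leq n-2$.
\end{definition}

Deleting a vertex $v_\infty$ from such a graph gives a primitive $\phi^4$ graph $G$. It is connected and has $\ell=n-2$ loops. Its edge set $E$ has $2\ell$ elements, and its spanning trees have $\ell$ edges. Let $\Psi_G=\sum_T\prod_{e\notin T}\alpha_e$, summed over spanning trees, and fix $e_0\in E$. The period is
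\[
I_\Gamma=\int_{\alpha_e>0,\ \alpha_{e_0}=1}\frac{1}{\Psi_G^2}\prod_{e\neq e_0}d\alpha_e .
\]
It depends neither on $e_0$ nor on $v_\infty$ \cite{Sch}. We use the variables $t_e=-\log\alpha_e$ and $c_e=\ee^{t_e}$, and write $t(A)=\sum_{e\in A}t_e$. Put
\[
\tau_G(t)=\sum_T \ee^{t(T)},\qquad \varphi(t)=2\log\tau_G(t)-t(E).
\]
The function $\varphi$ is unchanged when a constant is added to all the $t_e$, so
\begin{equation}\label{period}
I_\Gamma=\int_{t\in\R^E,\ 0\leq t_{e_0}<1}\ee^{-\varphi(t)}\,dt .
\end{equation}

A positive function $\rho$ on $\R^N$ is \emph{log-supermodular} if $\rho(x)\rho(y)\leq\rho(x\vee y)\rho(x\wedge y)$, where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. The \emph{random $4$-regular graph} on $n$ labelled vertices is obtained from a uniformly random perfect matching of the $4n$ half-edges. On $\R^4$ we write $dx$ for Lebesgue measure divided by $\pi^2$. We shall use the following known results.

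\begin{itemize}
\item[(A)] (Karlin and Rinott \cite{KR}.) Integrating a log-supermodular function over some of its variables gives a log-supermodular function of the others.
\item[(B)] (Lieb \cite{Lieb}.) The supremum $\sigma_0^2$ of
\[
\|f\|_{4/3}^{-2}\iint \frac{f(x)f(y)}{|x-y|^2}\,dx\,dy
\]
over nonzero $f\in L^{4/3}(\R^4)$ is attained at $f_0(x)=(1+|x|^2)^{-3}$.
\item[(C)] (Gaussian concentration; see \cite[\S7.1]{Led}.) Let $\xi$ be a centred Gaussian vector in a separable Banach space, and let $\sigma^2$ be the supremum of the variance of $\lambda(\xi)$ over linear forms $\lambda$ of norm at most $1$. Then $\PP(\|\xi\|\geq\EE\|\xi\|+r)\leq \ee^{-r^2/2\sigma^2}$ for $r\geq0$.
\item[(D)] (Brualdi \cite{Bru}.) For spanning trees $T,T^*$ of a graph there is a bijection $\pi:T\setminus T^*\to T^*\setminus T$ such that $(T^*\setminus\{\pi(e)\})\cup\{e\}$ is a spanning tree for every $e\in T\setminus T^*$.
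\item[(E)] (Bollob\'as \cite{Bol} and Wormald \cite{Wor}; see also \cite{Bor}.) The probability that the random $4$-regular graph is completed primitive tends to $\ee^{-15/4}$.
\end{itemize}

\begin{example}\label{threehalves}
For radial functions $dx$ becomes $s\,ds$, where $s=|x|^2$. Hence $\int f_0^{4/3}dx=1/6$. The average of $|x-y|^{-2}$ over the sphere $|y|^2=u$ is $1/\max(s,u)$, so
\[
\int\frac{f_0(y)}{|x-y|^2}\,dy=\frac1s\int_0^s\frac{u\,du}{(1+u)^3}+\int_s^\infty\frac{du}{(1+u)^3}=\frac1{2(1+|x|^2)} .
\]
It follows that $\sigma_0^2=6^{3/2}/12$, that is, $\sigma_0^4=3/2$.
\end{example}

\section{Signs and double covers}\label{sectSigns}

Let $\Gamma$ be any $4$-regular graph. Orient its edges, let $b_e\in\R^n$ be the incidence vector of $e$, and let $L_t=\sum_e c_e\,b_eb_e^T$ be the weighted Laplacian. For $m>0$ the matrix-tree theorem gives
\begin{equation}\label{forests}
F_\Gamma(t):=\det(L_t+m)=\sum_{A}\ee^{t(A)}\prod_{C}m|C| ,
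\end{equation}
where $A$ runs over spanning forests and $C$ over the vertex sets of the trees of $A$. In the notation of \cite{BY}, this is
\[
F_\Gamma=\Big(\prod_e c_e\Big)\sum_{\{v_1,\ldots,v_r\}}m^r\,\Phi_\Gamma^{\{v_1\},\ldots,\{v_r\}},
\]
a sum of spanning forest polynomials over all nonempty sets of roots.

\begin{prop}\label{dodgson}
Let $p_e(t)=\partial\log F_\Gamma/\partial t_e$ and
\[
Y_{ef}=\sqrt{c_ec_f}\;b_e^T(L_t+m)^{-1}b_f .
\]
Then $p_e=Y_{ee}\in[0,1]$ and
\begin{equation}\label{hessian}
\frac{\partial^2\log F_\Gamma}{\partial t_e\,\partial t_f}=\delta_{ef}\,p_e-Y_{ef}^2 .
\end{equation}
The function $\log F_\Gamma$ is convex, the map $p=(p_e)$ is $1$-Lipschitz for the Euclidean norm, and $1/F_\Gamma$ is log-supermodular.
\end{prop}

For $e\neq f$, equation \eqref{hessian} is the Dodgson identity \cite{Br,BY} for the cone over $\Gamma$.

\begin{proof}
The two formulas follow by differentiating a determinant and an inverse matrix. If a forest is chosen with probability proportional to its term in \eqref{forests}, then $p_e$ is the probability that it contains $e$, and the Hessian is the covariance matrix of the indicator functions of the edges. So the Hessian is positive semidefinite. The matrix $(Y_{ef})$ is positive semidefinite, hence so is $(Y_{ef}^2)$ by the Schur product theorem, and the Hessian is at most the identity. Finally, the mixed second derivatives of $-\log F_\Gamma$ are squares, which gives log-supermodularity.
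\end{proof}

\begin{definition}
A \emph{cutoff} is a pair $(V,m)$, where $m>0$ and $V:\R\to[0,\infty)$ is an even function with Lipschitz derivative such that $V(t)-\eta t^2/2$ is convex for some $\eta>0$. The \emph{regularized period} is
\[
Z(\Gamma)=\int_{\R^{E(\Gamma)}}\ee^{-U_\Gamma(t)}\,dt,\qquad
U_\Gamma(t)=2\log F_\Gamma(t)+\sum_{e}\big(V(t_e)-t_e\big).
\]
\end{definition}

Let $W=\int\ee^{t-V(t)}dt$ and $W'=W^{-1}\int\ee^{2t-V(t)}dt$. We have
\[
0\leq\log(F_\Gamma/m^n)\leq m^{-1}\operatorname{tr}L_t\leq 2m^{-1}\sum_ec_e ,
\]
so Jensen's inequality gives
\begin{equation}\label{apriori}
-\frac{8W'}{m}\leq\frac1n\log Z(\Gamma)-2\log\frac Wm\leq0 .
\end{equation}

The next lemma is a continuous form of an inequality of Ruozzi \cite{Ru}, who used it to compare partition functions on a graph and on its covers.

\begin{lemma}\label{ruozzi}
Let $\rho$ be a log-supermodular function on $\R^N\times\R^N$, and let $\rho_1,\rho_2$ be positive functions on $\R^N$, all three having Gaussian decay. If $\rho(x,y)\leq\rho_1(x\vee y)\rho_2(x\wedge y)$ for all $x,y$, then $\int\rho\leq\int\rho_1\int\rho_2$.
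\end{lemma}

\begin{proof}
Suppose that $N=1$ and $a>b$. Put $P=\rho_1(a)\rho_2(b)$ and $Q=\rho_1(b)\rho_2(a)$. Both $u=\rho(a,b)$ and $v=\rho(b,a)$ are at most $P$, and $uv\leq\rho(a,a)\rho(b,b)\leq PQ$. From $(P-u)(P-v)\geq0$ we obtain $u+v\leq P+Q$. Now integrate over $a>b$.

For general $N$, fix the first $N-1$ coordinates of $x$ and of $y$, and apply the case $N=1$ to the last ones. This shows that the three functions obtained by integrating out the last coordinates again satisfy the assumed inequality. By (A) we can conclude by induction.
\end{proof}

\begin{prop}\label{cover}
If $\widehat\Gamma$ is a double cover of $\Gamma$, then $Z(\widehat\Gamma)\leq Z(\Gamma)^2$.
\end{prop}

\begin{proof}
Order the two lifts of each edge, and write the variables of $\widehat\Gamma$ as $(t,t')$ with $t,t'\in\R^{E(\Gamma)}$. Splitting functions on the vertices of $\widehat\Gamma$ into even and odd parts gives
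\[
F_{\widehat\Gamma}(t,t)=\det(D-B)\det(D-B^-),
\]
where $B$ is the weighted adjacency matrix of $\Gamma$, $D=L_t+m+B$ is diagonal, and $B^-$ is obtained from $B$ by changing the signs of some edges. The matrix $D^{-1}B$ is nonnegative, has row sums less than $1$, and dominates the absolute value of $D^{-1}B^-$ entry by entry. The series $\log\det(1-X)=-\sum_k\operatorname{tr}X^k/k$ shows that $\det(D-B^-)\geq\det(D-B)$. Thus $F_{\widehat\Gamma}(t,t)\geq F_\Gamma(t)^2$.

The covering involution gives $F_{\widehat\Gamma}(t,t')=F_{\widehat\Gamma}(t',t)$. By Proposition \ref{dodgson} applied to $\widehat\Gamma$,
\begin{align*}
F_{\widehat\Gamma}(t,t')^2&\geq F_{\widehat\Gamma}(t\vee t',t\vee t')\,F_{\widehat\Gamma}(t\wedge t',t\wedge t')\\
&\geq F_\Gamma(t\vee t')^2\,F_\Gamma(t\wedge t')^2 .
\end{align*}
So Lemma \ref{ruozzi} applies to $\rho=\exp(-U_{\widehat\Gamma})$ and $\rho_1=\rho_2=\exp(-U_\Gamma)$.
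\end{proof}

\section{Tree-like graphs}\label{sectTree}

In this section the cutoff $(V,m)$ is fixed unless stated otherwise. In all sequences of graphs the number of vertices tends to infinity.

\begin{definition}\label{defseq}
A sequence of $4$-regular graphs is \emph{tree-like} if, for each $R$, the proportion of vertices whose ball of radius $R$ contains a cycle tends to $0$. (Self-loops and double edges are cycles.)

It is \emph{expanding} if there is an $h>0$ with the following property. For each $\varepsilon>0$ there is a $\delta>0$ such that, in all but finitely many of the graphs, any disjoint sets $S_1,\ldots,S_r$ of at most $\delta n$ vertices each satisfy
\[
\sum_i|\partial S_i|\geq h\sum_i|S_i|-\varepsilon n .
\]
\end{definition}

A sequence whose girth tends to infinity is tree-like, and a sequence of expanders in the usual sense is expanding.

\subsection{Locality}
The number of spanning trees of a graph is determined, to exponential order, by its local structure \cite{Ly}. Convexity allows us to carry this property through the integration over $t$.

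\begin{prop}\label{local}
There is a number $z(V,m)$ such that $n^{-1}\log Z(\Gamma)$ tends to $z(V,m)$ along every tree-like sequence.
\end{prop}

\begin{proof}
Let $\nu$ be the probability measure $\ee^{-U_\Gamma}dt/Z(\Gamma)$. Since $F_\Gamma$ is homogeneous of degree $n$ in the $c_e$ and $m$,
\[
m\frac{\partial}{\partial m}\,\frac{\log Z(\Gamma)}n=-2+\frac2n\,\EE_\nu\sum_ep_e .
\]
We will show that for each $m$ the right-hand side, which is bounded, has a limit common to all tree-like sequences. This suffices: integrate from $m$ to $M$ using dominated convergence, apply \eqref{apriori} at $M$, and let $M\to\infty$.

Attach independent standard Brownian motions $B_e$ to the edges, and consider the Langevin equation
\[
dX_s=-\nabla U_\Gamma(X_s)\,ds+\sqrt2\,dB_s,\qquad \frac{\partial U_\Gamma}{\partial t_e}=2p_e-1+V'(t_e).
\]
It preserves $\nu$. By Proposition \ref{dodgson}, $U_\Gamma-\eta|t|^2/2$ is convex, and $\nabla U_\Gamma$ is Lipschitz with a constant independent of $\Gamma$. Let $X$ and $X'$ be solutions driven by the same $B$, with $X_0=0$ and with $X'_0$ independent of $B$ and of law $\nu$. Convexity gives $|X_s-X'_s|\leq\ee^{-\eta s}|X'_0|$. Integration by parts gives
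\[
2n=\EE_\nu\langle t,\nabla U_\Gamma\rangle\geq\EE_\nu\sum_e(\eta t_e^2-|t_e|),
\]
so $\EE|X_0'|^2\leq Cn$ with $C$ depending only on $\eta$. As $p$ is $1$-Lipschitz,
\begin{equation}\label{mixing}
\frac1n\Big|\EE_\nu\sum_ep_e-\EE\sum_ep_e(X_s)\Big|\leq\sqrt{2C}\,\ee^{-\eta s}.
\end{equation}

Consider rules $H$ which assign to each $\Gamma$ a random vector in $\R^{E(\Gamma)}$, with the norm $\sup_\Gamma(\EE|H|^2/n)^{1/2}$. Say that $H$ has \emph{finite range} if, for some $R$, each $H_e$ is a square-integrable function of the isomorphism class of the ball of radius $R$ about $e$, decorated with its Brownian motions. Say that $H$ is \emph{local} if it is a norm limit of rules of finite range. There are only finitely many undecorated balls of each radius, so by truncation the approximating rules may be taken to be bounded.

Local rules form a closed vector space, which contains the constants and the increments of $B$. It is preserved by applying $V'$ to each coordinate. It is also preserved by $p$. Indeed, since $p$ is Lipschitz we may assume that $H$ is bounded and of finite range. The spectrum of $L_H+m$ then lies in a fixed compact subinterval of $(0,\infty)$. Approximating $1/x$ by polynomials on this interval approximates $p_e(H)=Y_{ee}$ uniformly by rules of finite range.

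It follows that the Euler approximations to $X_s$ are local. They converge to $X_s$ in our norm, because the Lipschitz constant of $\nabla U_\Gamma$ is uniform and $|\nabla U_\Gamma(0)|^2\leq2n$. So $X_s$ and $p(X_s)$ are local. For a rule $H$ of finite range, and hence for any local rule, $n^{-1}\EE\sum_eH_e$ has a limit common to all tree-like sequences. Letting $s\to\infty$ in \eqref{mixing} completes the proof.
\end{proof}

\subsection{Random graphs}
Events of merely exponentially small probability cannot prevent a random graph from being tree-like.

\begin{lemma}\label{sieve}
Let $A>0$, and let $\mathcal B$ be a class of graphs which contains the random $4$-regular graph with probability at least $\ee^{-An}$ for infinitely many $n$. Then $\mathcal B$ contains a sequence which is both tree-like and expanding.
\end{lemma}

\begin{proof}
Call $\Gamma$ \emph{$(\varepsilon,\delta)$-thin} if every subgraph whose components have at most $\delta n$ vertices has at most $\varepsilon n$ independent cycles. If this fails, then $\Gamma$ contains a forest whose trees have at most $\delta n$ vertices, and $k=\lceil\varepsilon n\rceil$ further edges, each with both ends in one tree.

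There are at most $(16n^2)^j/j!$ ways to choose the pairs of half-edges forming a forest with $j$ edges, and then at most $(16\delta n^2)^k/k!$ ways to choose the further edges. A given set of $i$ disjoint pairs occurs with probability
\[
\frac1{(4n-1)(4n-3)\cdots(4n-2i+1)}\leq\big((4n-1)!!\big)^{-i/2n}\leq\Big(\frac{\ee}{2n}\Big)^i .
\]
So, provided $8\ee^2\delta\leq\varepsilon$, thinness fails with probability at most
\[
\sum_j\frac{(8\ee n)^j}{j!}\,\frac{(8\ee\delta n)^k}{k!}\leq\ee^{8\ee n}\Big(\frac{8\ee^2\delta}{\varepsilon}\Big)^{\varepsilon n}.
\]
For $\varepsilon=1/i$, choose $\delta_i$ to make this at most $\ee^{-(A+1)n}$. Then for each $j$ the class $\mathcal B$ contains arbitrarily large graphs which are $(1/i,\delta_i)$-thin for all $i\leq j$. Choose one, $\Gamma_j$, with at least $j$ vertices.

In an $(\varepsilon,\delta)$-thin graph, disjoint sets $S_i$ of at most $\delta n$ vertices span at most $\sum|S_i|+\varepsilon n$ edges in all, so $\sum|\partial S_i|\geq2\sum|S_i|-2\varepsilon n$. Thus $(\Gamma_j)$ is expanding. If a positive proportion of the balls of radius $R$ contained a cycle, a greedy choice would give linearly many disjoint such balls, contradicting thinness. Thus $(\Gamma_j)$ is tree-like.
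\end{proof}

\subsection{The limiting value}
Define a finite measure and a bounded, continuous, positive definite function on $\R^4$ by
\[
d\mu=\ee^{-m|x|^2}dx,\qquad g(x)=\int_\R\exp\big(t-V(t)-\ee^t|x|^2\big)\,dt ,
\]
and put
\begin{equation}\label{sigma}
\sigma^2=\sup\Big\{\iint f(x)f(y)g(x-y)\,dx\,dy\ :\ \int|f|^{4/3}\ee^{m|x|^2/3}dx\leq1\Big\}.
\end{equation}
Since $V\geq0$ we have $0<g(x)\leq|x|^{-2}$, so $\sigma\leq\sigma_0$.

\begin{prop}\label{value}
We have $z(V,m)=4\log\sigma$.
\end{prop}

\begin{proof}
Writing $F_\Gamma^{-2}$ as a Gaussian integral over one point $x_v\in\R^4$ for each vertex, we get
\[
Z(\Gamma)=\int\prod_{uv\in E(\Gamma)}g(x_u-x_v)\prod_vd\mu(x_v).
\]
Let $\xi$ be the centred Gaussian field with covariance $g(x-y)$, viewed as a random element of $L^4(\mu)$. For the random $4$-regular graph, Wick's formula reads
\[
(4n-1)!!\;\EE Z(\Gamma)=\EE\|\xi\|^{4n}.
\]
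The linear forms of norm at most $1$ on $L^4(\mu)$ are the maps $\xi\mapsto\int f\xi\,dx$ with $f$ as in \eqref{sigma}. So $\sigma$ is the number which appears in (C). Bounding $\|\xi\|$ below by such a form, and above by (C), we find
\[
\sigma\big((4n-1)!!\big)^{1/4n}\leq\big(\EE\|\xi\|^{4n}\big)^{1/4n}\leq\EE\|\xi\|+\sigma\big((4n)!!\big)^{1/4n}.
\]
The two outer expressions are asymptotically equal, so $(\EE Z(\Gamma))^{1/n}\to\sigma^4$.

On the other hand, fix $\varepsilon>0$. By Proposition \ref{local}, the class of graphs with $|n^{-1}\log Z(\Gamma)-z(V,m)|>\varepsilon$ contains no tree-like sequence. By Lemma \ref{sieve} its probability is eventually less than $\ee^{-An}$, for every $A$. Since $n^{-1}\log Z(\Gamma)$ is bounded by \eqref{apriori}, it follows that $n^{-1}\log\EE Z(\Gamma)\to z(V,m)$.
\end{proof}

Towers of double covers now give a bound for each finite graph. The same device was used for matchings by Csikv\'ari \cite{Cs}, and the construction of the tower is due to Linial.

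\begin{cor}\label{Zlower}
For every simple $4$-regular graph and every cutoff, $Z(\Gamma)\geq\sigma^{4n}$.
\end{cor}

\begin{proof}
Form a double cover by crossing the two lifts of each edge independently with probability $1/2$. Each shortest cycle of $\Gamma$ lifts, with equal probabilities, to two cycles of the same length or to one of twice the length. So the expected number of cycles of that length is unchanged, while the trivial cover doubles it. Hence some double cover has fewer. Repeating this, we obtain a tower of double covers whose girth tends to infinity. Along it $n^{-1}\log Z$ does not increase, by Proposition \ref{cover}, and tends to $4\log\sigma$, by Propositions \ref{local} and \ref{value}.
\end{proof}

\section{Growth of Feynman periods}\label{sectGrowth}

From now on $\Gamma$ is completed primitive, and $G$, $E$, $\varphi$ are as in \eqref{period}.

\subsection{A lower bound for every graph}

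\begin{thm}\label{lower}
There is an absolute constant $c>0$ such that every completed primitive graph satisfies
\[
I_\Gamma\geq c\,\ell^{-7}(3/2)^\ell .
\]
\end{thm}

\begin{proof}
We may assume that $n$ is large. Here $C$ denotes absolute constants. Take the cutoff
\[
m=\frac1n,\qquad V(t)=\frac{t^2}n+\max(0,|t|-2\log n)^2 .
\]
Since $x^2\leq3\ee^{x/2}$ for $x\geq0$, we have $V(t)\leq6\ee^{|t|/2}/n$. In \eqref{sigma} take $f=f_0\,\ee^{-m|x|^2/4}/\|f_0\|_{4/3}$. The inequality $\ee^{-a}\geq1-a$ gives
\[
\sigma_0^2-\sigma^2\leq\frac Cn\iiint f_0(x)f_0(y)\,\ee^{t-\ee^t|x-y|^2}\big(\ee^{|t|/2}+|x|^2+|y|^2\big)\,dt\,dx\,dy .
\]
This integral is finite. For the terms $|x|^2$ and $|y|^2$, use Example \ref{threehalves}. For the term $\ee^{|t|/2}$, the integral over $t$ is at most $C(|x-y|^{-1}+|x-y|^{-3})$, and $f_0$ is bounded and integrable. Hence $\sigma^{4n}\geq C^{-1}(3/2)^n$.

Let $c_1,\ldots,c_4$ be the variables of the edges at $v_\infty$. Keeping in \eqref{forests} only the spanning trees in which $v_\infty$ is a leaf, we have
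\[
F_\Gamma\geq m\,(c_1+c_2+c_3+c_4)\,\tau_G\geq m\,(c_1c_2c_3c_4)^{1/4}\,\tau_G .
\]
Discard the factors $\ee^{-V(t_e)}\leq1$ for $e\in E\setminus\{e_0\}$. By the translation invariance of $\varphi$,
\[
Z(\Gamma)\leq m^{-2}\Big(\int\ee^{t/2-V}dt\Big)^4\Big(\int\ee^{-V}dt\Big)I_\Gamma\leq C\,n^6(\log n)\,I_\Gamma .
\]
The theorem follows from Corollary \ref{Zlower}.
\end{proof}

\subsection{Power counting}
Two edges of $G$ form an \emph{adjacent pair} if they share a vertex. There are at most $6n$ adjacent pairs, and each edge is in at most $6$ of them. For $t\in\R^E$ put
\[
\|\nabla t\|=\sum_{\{e,f\}\text{ adjacent}}|t_e-t_f|,\qquad M(t)=\max_Tt(T),
\]
the maximum being over spanning trees of $G$. The following is a form of the usual estimate in Hepp sectors; compare \cite{dCR,Pa}.

\begin{lemma}\label{power}
For all $t$ we have $\varphi(t)\geq2M(t)-t(E)\geq\|\nabla t\|/18$. Consequently $I_\Gamma\leq36^{2n}$, and the region $\|\nabla t\|>400n$ contributes at most $1$ to \eqref{period}.
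\end{lemma}

\begin{proof}
The first inequality is clear. For $A\subseteq E$ let $\omega(A)=2r(A)-|A|$, where $r(A)$ is the size of a maximal forest in $A$. Then $\omega(\emptyset)=\omega(E)=0$, and the greedy algorithm gives
\[
2M(t)-t(E)=\int_\R\omega(\{e:t_e>s\})\,ds .
\]
Suppose that $A\neq\emptyset,E$. For each component of $A$ containing an edge, let $b$ be the number of half-edges of $\Gamma$ at its vertices which do not belong to edges of $A$. Counting half-edges shows that $\omega(A)$ is the sum of $(b-4)/2$ over these components. We always have $b\geq6$: by primitivity if the component misses a vertex of $G$, and because $b=4+2|E\setminus A|$ otherwise. Hence $\omega(A)\geq\sum b/6$. At most $3\sum b$ adjacent pairs have exactly one edge in $A$, and integrating over $s$ gives the second inequality.

The line graph of $G$ is connected. Keeping only the adjacent pairs in one of its spanning trees, we see that the integral of $\ee^{-a\|\nabla t\|}$ over $0\leq t_{e_0}<1$ is at most $(2/a)^{2n}$ for $0<a\leq1$. Taking $a=1/18$ gives the bound on $I_\Gamma$. Taking $a=1/36$ bounds the stated region by $\ee^{-400n/36}\,72^{2n}\leq1$.
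\end{proof}

\subsection{Closing the gaps between scales}

\begin{prop}\label{gaps}
Consider an expanding sequence of completed primitive graphs. For every $\gamma>0$ there is a $\Lambda\geq1$ such that all but finitely many of them satisfy
\[
I_\Gamma\leq1+\ee^{\gamma n}\int_{[0,\Lambda]^E}\ee^{-\varphi(s)}\,ds .
\]
\end{prop}

\begin{proof}
Let $0<\varepsilon<1$, and let $h$ and $\delta$ be as in Definition \ref{defseq}. We write $C$ for constants depending only on $h$, and take $n$ large. Fix integers
\[
D\geq2\log(1/\varepsilon),\qquad K\geq(406+4D)/\varepsilon,
\]
and put $\Lambda=2K/\delta+1$. Let $t$ satisfy $0\leq t_{e_0}<1$ and $\|\nabla t\|\leq400n$, and put $k_e=\lfloor t_e\rfloor$.

\emph{Step 1: blocks.} Divide $\Z$ into blocks of $K$ consecutive integers, and say that $e$ lies in the block which contains $k_e$. Call an adjacent pair \emph{split} if its edges lie in different blocks. Call $e$ \emph{marginal} if $k_e$ is among the first $D$ or the last $D$ integers of its block. Averaged over the $K$ possible divisions, there are at most $406n/K$ split pairs and at most $4Dn/K$ marginal edges. Fix a division in which the two numbers add up to at most $\varepsilon n$.

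Call a block \emph{heavy} if at least $\delta n$ edges lie in it, and \emph{light} otherwise. There are at most $2/\delta$ heavy blocks. We claim that at most $C\varepsilon n$ edges lie in light blocks.

Call a vertex of $\Gamma$ \emph{mixed} if it is $v_\infty$, a neighbour of $v_\infty$, or the common vertex of a split pair. There are at most $\varepsilon n+5$ of these. For a light block $J$, let $S_J$ be the set of non-mixed vertices whose edges lie in $J$. These sets are disjoint and have at most $\delta n$ elements, and each edge leaving one of them ends at a mixed vertex. Therefore
\[
h\sum_J|S_J|\leq\varepsilon n+4(\varepsilon n+5).
\]
Each end of an edge lying in $J$ is mixed or belongs to $S_J$, and the claim follows. Let $X$ be the set of edges which are marginal or lie in a light block. Then $|X|\leq C\varepsilon n$.

\emph{Step 2: deleting the light blocks.} For $i\in\Z$, let $\theta(i)$ be the number of integers less than $i$ which belong to heavy blocks. Both $\theta(i)$ and $i-\theta(i)$ are nondecreasing, and the latter is constant on each heavy block. Put
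\[
u_e=k_e-\theta(k_e),\qquad s=t-u\in[0,\Lambda]^E .
\]
An adjacent pair with $u_e\neq u_f$ is split or lies in a light block. So $u$ belongs to the set $\mathcal U$ of vectors in $\Z^E$ which satisfy $-\Lambda\leq u_{e_0}\leq0$ and take different values on at most $C\varepsilon n$ adjacent pairs.

If $u_f>u_e$, then $k_f>k_e$, and so $s_f-s_e\geq-1$. If in addition $e,f\notin X$, then they lie in different heavy blocks and are not marginal, and so $s_f-s_e\geq D$.

\emph{Step 3: exchanging edges.} Let $\mathcal T$ be the set of spanning trees $T^*$ with $u(T^*)=M(u)$. Given any spanning tree $T$, choose $T^*\in\mathcal T$ with as many edges in common with $T$ as possible, and let $\pi$ be the bijection of (D). We have $u_{\pi(e)}\geq u_e$ because $T^*\in\mathcal T$. The inequality is strict, since otherwise exchanging $\pi(e)$ for $e$ would give a tree in $\mathcal T$ closer to $T$.

Let $j=|T\setminus T^*|$. The $j$ pairs $\{e,\pi(e)\}$ are disjoint, so at most $|X|$ of them meet $X$. By Step 2,
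\[
s(T)-s(T^*)\leq|X|-D\max(0,j-|X|).
\]
As $\ee^{-D}\leq\varepsilon^2$ and $|T\triangle T^*|=2j$, this implies
\[
\ee^{s(T)}\leq(\ee/\varepsilon^2)^{|X|}\,\varepsilon^{|T\triangle T^*|}\,\ee^{s(T^*)} .
\]
The tree $T$ is determined by $T^*$ and the subset $T\triangle T^*$ of $E$. Summing,
\begin{align*}
\tau_G(s)&\leq(\ee/\varepsilon^2)^{|X|}(1+\varepsilon)^{2n}\sum_{T^*\in\mathcal T}\ee^{s(T^*)}\\
&\leq(\ee/\varepsilon^2)^{|X|}(1+\varepsilon)^{2n}\,\ee^{-M(u)}\,\tau_G(t).
\end{align*}
Applying Lemma \ref{power} to $u$, we obtain
\begin{equation}\label{split}
\varphi(t)\geq\varphi(s)+\frac{\|\nabla u\|}{18}-\kappa n,\qquad\kappa=C\varepsilon\log(\ee/\varepsilon).
\end{equation}

\emph{Step 4: integration.} We have written each $t$ under consideration as $s+u$, with $s\in[0,\Lambda]^E$ and $u\in\mathcal U$ satisfying \eqref{split}. Together with Lemma \ref{power} this gives
\[
I_\Gamma\leq1+\ee^{\kappa n}\sum_{u\in\mathcal U}\ee^{-\|\nabla u\|/18}\int_{[0,\Lambda]^E}\ee^{-\varphi(s)}\,ds .
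\]
A vector $u$ is determined by $u_{e_0}$ and its differences along a spanning tree of the line graph. Since $\sum_{i\neq0}\ee^{-|i|/18}\leq36$, the sum over $\mathcal U$ is at most
\[
(\Lambda+1)\sum_{j\leq C\varepsilon n}\binom{2n}j36^j\leq(\Lambda+1)\,\varepsilon^{-C\varepsilon n}(1+36\varepsilon)^{2n}.
\]
If $\varepsilon$ is small enough in terms of $\gamma$ and $h$, the factor in front of the integral is at most $\ee^{\gamma n}$ for large $n$.
\end{proof}

\subsection{Families of minimal growth}

\begin{thm}\label{girth}
Along every tree-like, expanding sequence of completed primitive graphs, $I_\Gamma^{1/\ell}\to3/2$.
\end{thm}

\begin{proof}
By Theorem \ref{lower} only the upper bound is needed. Given $0<\gamma<1$, take $\Lambda$ from Proposition \ref{gaps} and use the cutoff
\[
m=\gamma^2,\qquad V(t)=\gamma t^2/\Lambda^2 .
\]
Let $t_e\in[0,\Lambda]$ for $e\in E$, and let $t_e\in[0,1]$ for the four edges at $v_\infty$. Then all $c_e\geq1$. Fix a spanning tree of $\Gamma$, and let $L_0$ be its unweighted Laplacian. Since $L_t\geq L_0$, the nonzero eigenvalues $\lambda_i$ of $L_t$ dominate those of $L_0$. Their products are $n\tau_\Gamma(t)$ and $n$ respectively. Hence
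\[
F_\Gamma(t)=mn\,\tau_\Gamma(t)\prod_i\Big(1+\frac m{\lambda_i}\Big)\leq\tau_\Gamma(t)\det(L_0+m).
\]
Expand the last determinant in spanning forests as in \eqref{forests}, and use $m|C|\leq\gamma\,\ee^{\gamma|C|}$. This gives
\[
\det(L_0+m)\leq\gamma(1+\gamma)^{n-1}\ee^{\gamma n}\leq\ee^{2\gamma n}.
\]

Now add the four edges at $v_\infty$ to $G$ one at a time. The first multiplies $\tau$ by $c_e\leq3$. Each later one multiplies it by $1+c_er$, where $r\leq n-1$ is the effective resistance between its ends. So $\tau_\Gamma\leq(3n)^4\tau_G$. Finally $\sum_eV(t_e)\leq2\gamma n$. Restricting the integral $Z(\Gamma)$ to these values of $t$, we find
\[
Z(\Gamma)\geq(3n)^{-8}\,\ee^{-6\gamma n}\int_{[0,\Lambda]^E}\ee^{-\varphi(t)}\,dt .
\]
Thus $I_\Gamma\leq1+(3n)^8\ee^{7\gamma n}Z(\Gamma)$ for all but finitely many graphs of the sequence. By Propositions \ref{local} and \ref{value}, $Z(\Gamma)^{1/n}$ tends to $\sigma^4\leq\sigma_0^4=3/2$. Let $\gamma\to0$.
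\end{proof}

\subsection{Averages and the beta function}
Write $\langle\,\cdot\,\rangle_\ell$ for the average over isomorphism classes of completed primitive graphs with $n=\ell+2$ vertices. The classes may be weighted either by $1/|\Aut\Gamma|$, as they are in field theory, or uniformly.

\begin{thm}\label{average}
With either weighting, for all $\varepsilon,A>0$ and all large $\ell$, the proportion of graphs with $|I_\Gamma^{1/\ell}-3/2|>\varepsilon$ is at most $\ee^{-A\ell}$. For every real $k$,
\[
\lim_{\ell\to\infty}\big\langle I_\Gamma^k\big\rangle_\ell^{1/\ell}=(3/2)^k .
\]
\end{thm}

\begin{proof}
By Theorem \ref{girth}, the class of completed primitive graphs with $|I_\Gamma^{1/\ell}-3/2|>\varepsilon$ contains no tree-like, expanding sequence. By Lemma \ref{sieve}, the random $4$-regular graph lies in this class with a probability which decays faster than any exponential. By (E) this remains true after conditioning on the graph being completed primitive.

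A simple graph arises from $24^nn!/|\Aut\Gamma|$ matchings, so the conditional law is the first weighting. A connected simple $4$-regular graph has at most $n\,24^n$ automorphisms, so passing to the uniform weighting changes proportions by at most an exponential factor. This proves the first statement. The second follows from it, because $\ell^{-1}\log I_\Gamma$ is bounded above and below by Lemma \ref{power} and Theorem \ref{lower}.
\end{proof}

Normalize the coupling so that the one-loop coefficient of the beta function is $3$. The contribution of the primitive graphs at $\ell\geq3$ loops is then, up to an alternating sign,
\[
\beta_\ell^{\mathrm{prim}}=48\,(\ell+2)\sum_\Gamma\frac{I_\Gamma}{|\Aut\Gamma|}
\]
(see \cite{KP,Bal}). For example, $\Gamma=K_5$ gives $\beta_3^{\mathrm{prim}}=12\zeta(3)$. In this normalization the instanton action is $1$.

\begin{cor}\label{beta}
We have $(\beta^{\mathrm{prim}}_\ell/\ell!)^{1/\ell}\to1$. In particular, the Borel transform of the primitive part of the beta function has radius of convergence exactly $1$.
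\end{cor}

\begin{proof}
By (E) and Stirling's formula,
\[
\sum_\Gamma\frac1{|\Aut\Gamma|}\sim\ee^{-15/4}\,\frac{(4n-1)!!}{24^n\,n!}=\big(2/3+o(1)\big)^\ell\,\ell!\,.
\]
Multiply by the case $k=1$ of Theorem \ref{average}.
\end{proof}

\begin{remark}
Theorems \ref{lower} and \ref{average} show that the smallest period, the typical period and the average period at $\ell$ loops all have the same exponential growth rate. Expansion was used only in Proposition \ref{gaps}. Does Theorem \ref{girth} hold for every tree-like sequence?
\end{remark}

\begin{remark}
Our lower bound is within a power of $\ell$ of the prediction \eqref{pred}, but the upper bound loses a factor $\ee^{o(\ell)}$, because the cutoff in \S\ref{sectTree} is held fixed as the graph grows. To reach \eqref{pred} along these lines one would need estimates which are uniform in the cutoff.
\end{remark}

\begin{thebibliography}{99}

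\bibitem{Bal}
P.-H. Balduf.
\newblock Statistics of Feynman amplitudes in $\phi^4$-theory.
\newblock {\em JHEP}, 11:160, 2023.

\bibitem{Bol}
B.~Bollob\'as.
\newblock A probabilistic proof of an asymptotic formula for the number of labelled regular graphs.
\newblock {\em European J. Combin.}, 1:311--316, 1980.

\bibitem{Bor}
M.~Borinsky.
\newblock Renormalized asymptotic enumeration of Feynman diagrams.
\newblock {\em Ann. Physics}, 385:95--135, 2017.

\bibitem{BF}
M.~Borinsky and A.~Favorito.
\newblock Feynman integrals at large loop order and the $\log$-$\Gamma$ distribution.
\newblock Preprint, 2025.

\bibitem{Bre}
S.~Breen.
\newblock Leading large order asymptotics for $(\phi^4)_2$ perturbation theory.
\newblock {\em Commun. Math. Phys.}, 92:179--194, 1983.

\bibitem{Br}
F.~Brown.
\newblock On the periods of some Feynman integrals.
\newblock arXiv:0910.0114.

\bibitem{BS}
F.~Brown and O.~Schnetz.
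\newblock Single-valued multiple polylogarithms and a proof of the zig-zag conjecture.
\newblock {\em J. Number Theory}, 148:478--506, 2015.

\bibitem{BY}
F.~Brown and K.~Yeats.
\newblock Spanning forest polynomials and the transcendental weight of Feynman graphs.
\newblock {\em Commun. Math. Phys.}, 301:357--382, 2011. arXiv:0910.5429.

\bibitem{Bru}
R.~A. Brualdi.
\newblock Comments on bases in dependence structures.
\newblock {\em Bull. Austral. Math. Soc.}, 1:161--167, 1969.

\bibitem{dCR}
C.~de Calan and V.~Rivasseau.
\newblock Local existence of the Borel transform in Euclidean $\Phi^4_4$.
\newblock {\em Commun. Math. Phys.}, 82:69--100, 1981.

\bibitem{Cs}
P.~Csikv\'ari.
\newblock Lower matching conjecture, and a new proof of Schrijver's and Gurvits's theorems.
\newblock {\em J. Eur. Math. Soc.}, 19:1811--1844, 2017.

\bibitem{KR}
S.~Karlin and Y.~Rinott.
\newblock Classes of orderings of measures and related correlation inequalities. I.
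\newblock {\em J. Multivariate Anal.}, 10:467--498, 1980.

\bibitem{KP}
M.~V. Kompaniets and E.~Panzer.
\newblock Minimally subtracted six-loop renormalization of $O(n)$-symmetric $\phi^4$ theory and critical exponents.
\newblock {\em Phys. Rev. D}, 96:036016, 2017.

\bibitem{Led}
M.~Ledoux.
\newblock {\em The Concentration of Measure Phenomenon}.
\newblock American Mathematical Society, 2001.

\bibitem{Lieb}
E.~H. Lieb.
\newblock Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities.
\newblock {\em Ann. of Math.}, 118:349--374, 1983.

\bibitem{Lip}
L.~N. Lipatov.
\newblock Divergence of the perturbation-theory series and the quasi-classical theory.
\newblock {\em Sov. Phys. JETP}, 45:216--223, 1977.

\bibitem{Ly}
R.~Lyons.
\newblock Asymptotic enumeration of spanning trees.
\newblock {\em Combin. Probab. Comput.}, 14:491--522, 2005.

\bibitem{MNRS}
J.~Magnen, F.~Nicol\`o, V.~Rivasseau, and R.~S\'en\'eor.
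\newblock A Lipatov bound for $\phi^4_4$ Euclidean field theory.
\newblock {\em Commun. Math. Phys.}, 108:257--289, 1987.

\bibitem{MR}
J.~Magnen and V.~Rivasseau.
\newblock The Lipatov argument for $\phi^4_3$ perturbation theory.
\newblock {\em Commun. Math. Phys.}, 102:59--88, 1985.

\bibitem{MWB}
A.~J. McKane, D.~J. Wallace, and O.~F. de Alcantara Bonfim.
\newblock Non-perturbative renormalisation using dimensional regularisation: applications to the $\varepsilon$ expansion.
\newblock {\em J. Phys. A}, 17:1861--1876, 1984.

\bibitem{Pa}
E.~Panzer.
\newblock Hepp's bound for Feynman graphs and matroids.
\newblock {\em Ann. Inst. Henri Poincar\'e D}, 10:31--119, 2023.

\bibitem{Ru}
N.~Ruozzi.
\newblock The Bethe partition function of log-supermodular graphical models.
\newblock In {\em Advances in Neural Information Processing Systems 25}, 2012.

\bibitem{Sch}
O.~Schnetz.
\newblock Quantum periods: A census of $\phi^4$-transcendentals.
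\newblock {\em Commun. Number Theory Phys.}, 4:1--47, 2010.

\bibitem{Wor}
N.~C. Wormald.
\newblock The asymptotic connectivity of labelled regular graphs.
\newblock {\em J. Combin. Theory Ser. B}, 31:156--167, 1981.

\end{thebibliography}

\end{document}
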